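\documentclass[12pt,a4paper,reqno]{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}

\title{On the Undecidability of Quantum Entropy Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The basic inequality for the von Neumann entropy is strong subadditivity, and most entropic arguments in quantum information theory reduce to it. A long-standing problem, going back to Pippenger, is to describe all linear inequalities between the entropies of the marginals of a multipartite state. We show that there is no effective description. For some fixed number of parties, it is undecidable whether a linear inequality with integer coefficients holds for all quantum states, and the quantum entropy cone is not semialgebraic. The main tool is a quantum version of the copy lemma. It applies to states in which every system is present several times, and its error is linear in the entropies and independent of all dimensions.
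\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Preliminaries}

Much of what is known about entropies of composite quantum systems rests on the \emph{strong subadditivity theorem} of Lieb and Ruskai \cite{lr}. Let $\rho$ be a state, i.e.\ a positive semidefinite matrix of trace one, on a tensor product of $n$ finite-dimensional Hilbert spaces. We call the factors \emph{parties} or \emph{legs}. For a set $U$ of legs let $\rho_U$ be the marginal and $S(U)=-\tr\rho_U\log\rho_U$ its entropy, with logarithms to base $2$. We write $UW$ for $U\cup W$ and put $S(U|W)=S(UW)-S(W)$. For disjoint $U,W,Y$ one then has
\begin{equation}\label{ssa}
S(U|WY)\leq S(U|W)\qquad\text{and}\qquad S(U|W)+S(U|Y)\geq 0 .
\end{equation}
The first inequality is strong subadditivity. The second, \emph{weak monotonicity}, follows from it by purification.

Pippenger \cite{pip} proved that the closure $\overline\Sigma_n\subseteq\mathbb R^{2^n}$ of the set of all vectors $(S(U))_U$ is a convex cone, and that (\ref{ssa}) describes it for $n\leq3$. A linear inequality is \emph{valid} if it holds on this \emph{quantum entropy cone}, that is, for all states in all dimensions. The general problem is to determine the valid inequalities. In its weakest form it asks whether they can be recognized by an algorithm, or whether $\overline\Sigma_n$ can at least be described by finitely many polynomial conditions. We answer both questions in the negative.

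For the Shannon entropy, the standard source of further inequalities is the \emph{copy lemma} \cite{zy,dfz,mat}: a family of random variables can be extended by a second copy of itself, which shares a prescribed subfamily with the first and is conditionally independent of it. Quantum systems cannot be shared in this way, and so the lemma has no direct analogue for states.

Validity is a statement about matrices of all sizes at once. Drescher, Netzer and Thom \cite[Section 2]{dnt} showed how much such statements can express. Finitely many matrix relations can encode a finitely presented object, so that the existence of a nontrivial solution of some size is undecidable, and integers become available through ranks and traces. Similarly, we write down finitely many relations between entropies whose nontrivial solutions encode halting computations, with integers stored as dimensions. However, a single linear inequality cannot impose relations. It can only charge a price for violating them. We therefore have to control approximate solutions, with an error that is linear in the violation and independent of the dimension. This is the main difficulty in the quantum setting.

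Let us fix some notation. For any set function $H$ we define $H(U|W)$ as above, and $I(U;W|Y)=H(U|Y)-H(U|WY)$. A \emph{polymatroid} is a monotone submodular set function with $H(\emptyset)=0$. In a polymatroid, the \emph{total correlation} $\sum_iH(U_i)-H(\bigcup_iU_i)$ does not increase when the sets $U_i$ are shrunk or merged. For a vector $\phi$ in a tensor product, $\phi_U$ is the marginal of $|\phi\rangle\langle\phi|$ on $U$. We can also read $\phi$ as a matrix whose rows belong to $U$ and whose columns belong to the other legs. Its trace norm is denoted by $\|\phi\|_{U,1}$ and its operator norm by $\|\phi\|_{U,\infty}$. So $\|\phi\|_{U,\infty}^2=\|\phi_U\|$, and by monotonicity of the R\'enyi entropies every unit vector satisfies
\begin{equation}\label{renyi}
-2\log\|\phi\|_{U,\infty}\ \leq\ S(U)\ \leq\ 2\log\|\phi\|_{U,1}.
\end{equation}

In the second section we review earlier results, state the main theorem, and construct the inequalities together with their counterexamples. In the third section we prove the quantum copy lemma (Theorem \ref{copy}) and use it to show that the remaining inequalities are valid. Some elementary estimates are collected in the Appendix.

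\section{Counterexamples, Undecidability, and Consequences}

Two lines of earlier work are close to ours. On the quantum side, Linden and Winter \cite{lw}, and later Cadney, Linden and Winter \cite{clw}, found inequalities that do not follow from (\ref{ssa}). These are \emph{constrained}: they require certain conditional mutual informations to vanish exactly, and so they do not directly restrict the closure $\overline\Sigma_n$. We know of no published unconstrained inequality beyond (\ref{ssa}), and the existence of one is listed as open in \cite{ghhs}. It is also not possible to simply borrow from the classical theory, since classical entropy inequalities can fail for quantum states even without entanglement \cite{fan}.

On the classical side, Li \cite{li} and K\"uhne and Yashfe \cite{ky} proved that constrained inequalities are undecidable. Yashfe \cite{yas} used the copy lemma to prove the same for membership in the closed classical cone. The decision problem for unconstrained inequalities is discussed in \cite{akns}. For ranks of subspaces in place of entropies, the corresponding cone was recently shown not to be semialgebraic \cite{lrc}. None of these results gives a valid inequality for quantum states.

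Here is our main result.

\begin{thm}\label{main}
Let $R\subseteq\mathbb N=\{0,1,\ldots\}$ be recursively enumerable. There are $n,c\in\mathbb N$ and linear forms $\ell_1,\ell_2,\ell_3,\Delta$ with integer coefficients in the entropies of $n$ parties, such that the inequalities
\begin{equation}\tag{$*_k$}
(2k+3)\,\ell_2\ \leq\ k(k+2)\,\ell_1+2\,\ell_3+2^{c(k+1)^3}\Delta
\end{equation}
have the following properties.
\begin{itemize}
\item[(i)] If $k\in R$, then $(*_k)$ is violated by a diagonal state with $\Delta=0$.
\item[(ii)] If $k\in\mathbb N\setminus R$, then $(*_k)$ holds for all quantum states.
\end{itemize}
\end{thm}

Part (i) is proved at the end of this section, and part (ii) in the next one. We first record what follows.

\begin{cor}\label{undec}
For every sufficiently large fixed $n$ the following hold.
\begin{itemize}
\item[(i)] Validity of linear inequalities with integer coefficients for the von Neumann entropies of $n$ parties is undecidable. More precisely, it is complete among the complements of recursively enumerable sets.
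\item[(ii)] The cone $\overline\Sigma_n$ is not semialgebraic.
\end{itemize}
\end{cor}

\begin{proof}
Let $R$ be the halting problem. Theorem \ref{main} persists when parties are added, and $k\mapsto(*_k)$ is computable. This gives hardness. Conversely, an invalid inequality is violated by a state with entries in $\mathbb Q[i]$, by continuity. Entropies of such states can be computed to any precision, so the invalid inequalities can be enumerated.

Suppose that $\overline\Sigma_n$ is semialgebraic. Consider the set of $x\in\mathbb R$ for which there is $C\in\mathbb R$ with $(2x+3)\ell_2\leq x(x+2)\ell_1+2\ell_3+C\Delta$ on $\overline\Sigma_n$. By quantifier elimination \cite{bcr} it is a finite union of points and intervals. Its intersection with $\mathbb N$ is $\mathbb N\setminus R$, which is neither finite nor cofinite. This is a contradiction.
\end{proof}

\begin{rem}
It follows that no recursively enumerable list of valid inequalities with integer coefficients, and in particular not (\ref{ssa}), generates all valid ones by nonnegative combinations. Moreover, if ZFC is consistent, then some valid $(*_k)$ cannot be proved in it, since ZFC refutes each invalid one.
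\end{rem}

We now construct the forms. Let $\Sigma$ be a finite alphabet containing a \emph{void} letter $\circ$. A \emph{word} of length $|w|\geq1$ is a map $w\colon\mathbb Z\to\Sigma$ with $w_j\neq\circ$ exactly for $0\leq j<|w|$. A \emph{system} consists of a finite set of \emph{registers} and finitely many \emph{rules} $\varrho=(P,Q,f,\mathcal A)$. Here $P$ and $Q$ are disjoint sets of registers, $f\colon\Sigma^3\to\Sigma$ satisfies $f({\circ}{\circ}{\circ})=\circ$, and $\mathcal A$ is a set of triples $abc$ with $b\neq\circ$ and $f(abc)\neq\circ$. We put $(fw)_j=f(w_{j-1}w_jw_{j+1})$. The rule \emph{applies} to $w$ if $w_{j-1}w_jw_{j+1}\in\mathcal A$ for some $j$. It stands for the inequality
\begin{equation}\label{rule}
\sum_{p\in P}p(w)\ \leq\ \sum_{q\in Q}q(fw).
\end{equation}
A \emph{weighting} assigns a number $q(w)\in\mathbb N$ to each register $q$ and word $w$, almost all of them zero, subject to the following condition. For each rule, the words to which it applies and for which the left side of (\ref{rule}) is positive are mapped injectively to words by $f$, and they satisfy (\ref{rule}).

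To a system we attach a finite set $\mathcal V$ of variables. For $i\in\mathbb Z/4$, registers $q$, rules $\varrho$ and letters $a,b,c$, it contains
\[
X^i_{q,a}\quad(a\neq\circ),\qquad F^i_{q,ab}\quad(ab\neq{\circ}{\circ}),\qquad T^i_{\varrho,abc}\quad(f(abc)\neq\circ).
\]
A symbol with an excluded index denotes the empty set. An omitted lower index means the union over all its values, and an index $P$ means the union over $p\in P$. Put
\[
O^i=X^iX^{i+1}X^{i+2}F^iF^{i+1}T^{i+1}.
\]
The \emph{relations} are the following linear expressions in a set function $H$ on $\mathcal V$, for all values of the indices:
\begin{itemize}
\item[(R1)] $I(X^{i+3};O^i)$ and $\sum_qH(X^i_q)-H(X^i)$,
\item[(R2)] $H(F^i_{q,ab}\,|\,X^i_{q,a}X^{i+1}_{q,b})$,
\item[(R3)] $H(X^i_{q,a}\,|\,X^{i+1}_{q,b}F^i_{q,ab})$ and $H(X^{i+1}_{q,b}\,|\,X^i_{q,a}F^i_{q,ab})$, for $a,b\neq\circ$.
\end{itemize}
For each rule $\varrho=(P,Q,f,\mathcal A)$ we abbreviate $a'=f(abc)$, $b'=f(bcd)$, $T=T^i_{\varrho,abc}$ and $W=X^{i-1}_{P,a}X^i_{P,b}X^{i+1}_{P,c}$, and add
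\begin{itemize}
\item[(R4)] $I(T;W)$, $H(T\,|\,WX^i_{Q,a'})$ and $H(X^i_{Q,a'}\,|\,WT)$,
\item[(R5)] $H(X^i_{P,b}\,|\,X^i_{Q,a'}\,T\,F^{i-1}_{P,ab}F^i_{P,bc})$, for $abc\in\mathcal A$,
\item[(R6)] $H(F^i_{Q,a'b'}\,|\,F^{i-1}_{P,ab}F^i_{P,bc}F^{i+1}_{P,cd}\,T\,T^{i+1}_{\varrho,bcd})$, for each block $abcd$ of consecutive letters that occurs in some word.
\end{itemize}
One should think of the $X$ as independent vectors sitting on the cells of a tape, of $F$ as a test that neighbouring vectors match, and of $T$ as the graph of a linear map from $P$ to $Q$. Then (R5) says that this map is injective where the rule applies, and (R6) says that it respects the tests.

\begin{prop}\label{model}
For every weighting there are finite random variables, indexed by $\mathcal V$, on whose Shannon entropy $H$ all relations vanish, and such that
\[
H(X^0_{q,a}\,|\,F^{-1}_{q,\circ a}F^0_{q,a\circ})=q(a)
\]
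for every register $q$ and every one-letter word $a$.
\end{prop}

\begin{proof}
For each $q$ and $w$ take $q(w)$ \emph{tokens} with register $q$ and word $w$. For each token $\omega$ with word $w$ take independent uniform bits $z(\omega,j)$, $0\leq j<|w|$. All variables will be tuples of $\mathbb F_2$-linear forms in these bits. Hence $H(U|W)=0$ holds if $U$ vanishes whenever $W$ does.

Let $j$ run through the residue class $i$, let $\omega$ run through the tokens with register $q$, and let $w$ be the word of $\omega$. Then $X^i_{q,a}$ consists of the bits $z(\omega,j)$ with $w_j=a$, and $F^i_{q,ab}$ consists of
\begin{align*}
&z(\omega,j)+z(\omega,j+1) &&\text{if } w_j=a\neq\circ \text{ and } w_{j+1}=b\neq\circ,\\
&z(\omega,j) &&\text{if } w_j=a\neq\circ \text{ and } w_{j+1}\neq b,\\
&z(\omega,j+1) &&\text{if } w_j\neq a \text{ and } w_{j+1}=b\neq\circ.
\end{align*}
For a rule $\varrho$, consider the tokens with register in $P$ to whose word it applies. By the definition of a weighting there is an injection $\iota$ from these to the tokens with register in $Q$, which changes the word $w$ to $fw$. For a triple $abc$ with $a'\neq\circ$, let $\kappa\in\{-1,0,1\}$ be the position of a non-void letter relative to the middle, with $\kappa=0$ if $b\neq\circ$. We obtain $T^i_{\varrho,abc}$ from $X^i_{Q,a'}$ by replacing the entry $z(\iota\omega,j)$ with $z(\iota\omega,j)+z(\omega,j+\kappa)$ whenever the word $w$ of $\omega$ has $w_{j-1}w_jw_{j+1}=abc$.

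Now (R1)--(R4) vanish by construction, where (R4) uses $P\cap Q=\emptyset$. The displayed formula holds because the only entries of $X^0_{q,a}$ not revealed by the two tests are those of tokens with word $a$.

For the other relations we make an observation. Place a block of letters that occurs in some word at the positions $j-1,j,\ldots$, and assume that the tests $F_P$ of its consecutive pairs vanish. Let $\omega$ be a token with register in $P$ and word $w$. Consider the bits $z(\omega,l)$ at those positions $l$ where $w$ agrees with a non-void letter of the block. \emph{If $w$ agrees with the whole block, these bits are equal, and otherwise they are zero.} The first case is clear. In the second, walk from $l$ towards a position of disagreement. The non-void letters form an interval both in $w$ and in the block, so no void letter is passed before the first disagreement. The bits along the way are equal, and the last of them is an entry of a vanishing test.

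Assume that the conditioning variables in (R5) vanish. An entry $z(\omega,j)$ of $X^i_{P,b}$ is zero unless the word of $\omega$ shows $abc$ around $j$. In that case $\iota\omega$ is defined, and $z(\omega,j)=z(\iota\omega,j)=0$.

Assume that the conditioning variables in (R6) vanish. Then entries $z(\omega',j)$ of $X^i_{Q,a'}$ and $z(\omega',j+1)$ of $X^{i+1}_{Q,b'}$ are zero, unless $\omega'=\iota\omega$ and the word of $\omega$ shows $abcd$ at $j-1,\ldots,j+2$. In that case the word of $\omega'$ shows $a'b'$ at $j,j+1$, and the two bits are equal if both exist. So $F^i_{Q,a'b'}$ vanishes.
\end{proof}

Now choose a deterministic Turing machine $M$ with tape cells $0,1,2,\ldots$ that halts on the unary input $k$ if and only if $k\in R$. We write its configurations as words $w^0,w^1,\ldots$, listing the input cells and all cells visited so far, with the state attached to the letter under the head. We arrange that $w^0=v_k$, where $v_j$ denotes the word $\triangleright1^j$. We may also assume
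\begin{equation}\label{slow}
|w^t|\leq k+3+\log(t+1).
\end{equation}
Indeed, after locating the end of its input, $M$ can run a binary counter on an extra track of the visited cells through all its values before each visit to a new cell.

One step of $M$ is given by a map $f_M\colon\Sigma^3\to\Sigma$ that keeps non-void cells non-void. For $f_M$ we let $\mathcal A$ be the set of triples whose middle letter carries a non-halting state. We also use the identity $abc\mapsto b$ and two modifications of it. The map $f_+$ takes the value $1$ if $a\neq\circ=b$, and so appends a letter $1$. The map $f_-$ takes the value $\circ$ if $c=\circ$, and so deletes the last letter. For these three maps, $\mathcal A$ consists of all triples allowed by the definition of a rule. Our system has ten registers and the following eleven rules, written in the form (\ref{rule}):
\begin{align*}
\alpha(w)&\leq\alpha'(f_-w), & \alpha'(w)&\leq\alpha(w),\\
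\beta'(w)&\leq\beta(f_+w), & \beta(w)&\leq\beta'(w)+\alpha(w),\\
\beta''(w)&\leq\beta(f_+w), & \beta(w)&\leq\beta'(w)+\beta''(w)+\eta(w),\\
\gamma(w)&\leq\gamma'(f_-w), & \gamma'(w)+\beta(w)&\leq\gamma(w),\\
\eta(w)&\leq\eta'(w), & \eta'(w)+\eta''(w)&\leq\eta(f_Mw),\\
\eta(w)&\leq\eta''(w). &&
\end{align*}
The registers $\alpha,\beta,\gamma$ will select the input, and $\eta$ doubles with each step of $M$. The device of doubling a quantity along a computation, so that errors become summable, is due to Mehta, Slofstra and Zhao \cite{msz}, who used it for traces of projections.

The parties in Theorem \ref{main} are the pairs $(v,j)$ with $v\in\mathcal V$ and $1\leq j\leq2^{|\mathcal V|}+8$. We call $(v,j)$ a \emph{copy} of $v$. For $E\subseteq\mathcal V$ put $h(E)=S(E\times\{1\})$, and let $\ell_1,\ell_2,\ell_3$ be
\[
h(X^0_{q,\triangleright}\,|\,F^{-1}_{q,\circ\triangleright}F^0_{q,\triangleright\circ})\qquad\text{for } q=\alpha,\beta,\gamma,\text{ respectively.}
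\]
Let $\Delta_0$ be the sum of $S(x|y)$ over all ordered pairs of distinct copies of the same variable. With $s$ the number of relations, we finally set
\[
\Delta=(s|\mathcal V|+1)\,\Delta_0+(\text{sum of all relations, evaluated at } h).
\]

\begin{proof}[Proof of Theorem \ref{main} (i)]
Let $M$ halt on input $k$. For $0\leq j\leq k$ put
\[
\alpha(v_j)=1,\qquad\beta(v_j)=k+1-j,\qquad\gamma(v_j)=\tbinom{k+2-j}{2},
\]
and put $\eta(w^t)=2^t$ along the finite computation. All other values of these four registers are zero. On the words $v_j$, let $\alpha',\beta',\gamma'$ take the value of $\alpha,\beta,\gamma$ at $v_{j+1}$, and let them vanish elsewhere. Put $\beta''=\beta'$ and $\eta'=\eta''=\eta$.

This is a weighting. Note that $\beta(v_j)\leq2\beta(v_{j+1})$ fails only for $j=k$, where $\eta(v_k)=1$ makes up for it, and that the $w^t$ are distinct because $M$ halts. Take the random variables from Proposition \ref{model}, and let every copy of $v$ carry the value of $v$. This is a diagonal state with $\Delta=0$, $\ell_1=1$, $\ell_2=k+1$ and $2\ell_3=(k+1)(k+2)$. The left side of $(*_k)$ exceeds the right side by $1$.
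\end{proof}

\section{Some Quantum Copying}

To prove validity we have to unfold the four cells described by $\mathcal V$ into an arbitrarily long tape. For random variables this would be done with the copy lemma. We now show that the extra copies make it possible for quantum states as well.

\begin{defi}
An \emph{array} on a finite set $V$ with $r\geq4$ \emph{rows} is a state on the legs $V\times\{1,\ldots,r\}$, together with a positive factor by which all its entropies are multiplied. Its \emph{profile} is the set function $h(E)=S(E\times\{1\})$ on $V$. Its \emph{defect} is the maximum of $S(x|y)$ over all distinct copies $x,y$ of the same variable.
\end{defi}

The following is our quantum copy lemma.

\begin{thm}\label{copy}
There is an absolute constant $c_0$ with the following property. Consider an array on $V$ with $r\geq2^n+8$ rows, where $n=|V|$, with profile $h$ and defect at most $\delta$, where $\delta>0$. Let $\emptyset\neq A\subseteq V$, and let $V^*=\{v^*\mid v\in V\}$ be a second copy of $V$, with $v^*=v$ exactly for $v\in A$. Put $\delta'=c_0n^2r\delta$.

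Then there is an array on $V\cup V^*$ of defect at most $\delta'$, whose profile $h'$ satisfies
\begin{gather*}
|h'(E)-h(E)|\leq\delta'\quad\text{and}\quad|h'(E^*)-h(E)|\leq\delta'\qquad\text{for all } E\subseteq V,\\
h'(V\cup V^*)\geq2h(V)-h(A)-\delta'.
\end{gather*}
It has $r-4$ rows if $A\neq V$, and $2r-8$ rows if $A=V$.
\end{thm}

A few comments may help in reading the proof. The last inequality says that $V$ and $V^*$ are almost independent given $A$. The case $A=V$ creates no new variables, but it replenishes the rows that the other cases use up.

The new state will be a density matrix, read as a vector. This resembles the canonical purification of \cite{df}, except that we do not take a square root. For this to preserve entropies, many overlapping marginals have to be almost flat at the same time. Such simultaneous smoothing is a well-known difficulty for general states \cite{drf}. In Step 2 we achieve it with the help of two auxiliary rows.

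\begin{proof}[Proof of Theorem \ref{copy}]
By homogeneity we may assume that the factor of the array is $1$. Let $\psi$ be the $N$-th tensor power of a purification of the state. Each leg now stands for its $N$-th power, and the purifying system is one more leg. The symbol $S$ still refers to the original state. Put
\[
K=2^{3N\delta},\qquad d_E=2^{Nh(E)}.
\]
We write $a\lesssim b$ if $a\leq K^{c_1nr}b$ for all large $N$, with some absolute constant $c_1$.

For a set $U$ of legs, let $\Pi_U$ be the spectral projection of $\psi_U$ for the interval with endpoints $2^{-N(S(U)\pm\delta)}$. Then
\begin{equation}\label{typ}
\Pi_U\leq2^{N(S(U)+\delta)}\psi_U,\qquad\Pi_U\psi_U\Pi_U\leq2^{-N(S(U)-\delta)}.
\end{equation}
In particular $\rk\Pi_U\leq2^{N(S(U)+\delta)}$. By the law of large numbers, $\|\Pi_U\psi-\psi\|\to0$ for $N\to\infty$.

We call the rows $1,\ldots,r-4$ \emph{main} and the rows $r-1,r$ \emph{auxiliary}. For the nonempty sets $E\subseteq V$ choose distinct main rows $j(E)$, and put
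\[
U_E=E\times\{j(E)\},\qquad B_0=A\times\{r-2\},\qquad B=A\times\{r-3,r-2\}.
\]
Let $L$ be the set of all legs outside $B$, including the purifying one. By Lemma \ref{exch} (i) from the Appendix, $S(U_E)$ is within $4n\delta$ of $h(E)$, and $S(B_0)$ and $S(B)$ are within $4n\delta$ of $h(A)$. The entropy of any copy of $v$ is within $4\delta$ of $h(v)$.

\smallskip\noindent
\emph{Step 1: Flattening disjoint sets.}
The sets $U_E$ and $B_0$ are pairwise disjoint. Apply their projections to $\psi$, and then apply $\Pi_y$ for every $y\in V\times\{1,\ldots,r\}$. Call the result $\phi_0$. A contraction that acts inside $U$, or inside its complement, does not increase $\|\cdot\|_{U,p}$. So (\ref{typ}) gives
\begin{equation}\label{flat0}
\|\phi_0\|^2_{U_E,1}\lesssim d_E,\qquad\|\phi_0\|^2_{U_E,\infty}\lesssim d_E^{-1},\qquad\|\phi_0\|^2_{B_0,\infty}\lesssim d_A^{-1}.
\end{equation}
Since $(\Pi_U\psi)_U\leq\psi_U$, we also have $(\phi_0)_y\leq\Pi_y\psi_y\Pi_y$. Hence $\|\phi_0\|^2_{y,\infty}\lesssim d_v^{-1}$ for each copy $y$ of $v$.

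\smallskip\noindent
\emph{Step 2: Flattening overlapping sets.}
For distinct copies $o,z$ of $v$ put $\Lambda_{oz}=\Pi_o\Pi_z\Pi_{oz}\Pi_z\Pi_o$. Then $0\leq\Lambda_{oz}\leq1$, and (\ref{typ}) yields
\[
\tr_o\Lambda_{oz}\leq2^{N(S(oz)+\delta)}\,\Pi_z\psi_z\Pi_z\leq2^{N(S(o|z)+2\delta)}\leq K.
\]
In the same way $\tr_z\Lambda_{oz}\leq K$. Moreover $\tr\Lambda_{oz}\leq\rk\Pi_{oz}\lesssim d_v$. For $v\in V$ and $2\leq j\leq r-2$, let $o,o'$ be the two auxiliary copies of $v$, let $x=(v,1)$ and $y=(v,j)$, and put
\[
G_{v,j}=\Lambda_{oo'}\Lambda_{ox}\Lambda_{oy}\Lambda_{oo'}.
\]
Apply all these operators to $\phi_0$, in any order, and call the result $\phi$. It arises from $\psi$ by a fixed number of contractions, each of which asymptotically fixes $\psi$. Thus $\|\phi\|\leq1$ and $\|\phi-\psi\|\to0$. We claim:
\begin{itemize}
\item[(a)] $\|\phi\|^2_{U_E,1}\lesssim d_E$ and $\|\phi\|^2_{U_E,\infty}\lesssim d_E^{-1}$.
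\item[(b)] $\|\phi\|^2_{y,\infty}\lesssim d_v^{-1}$ for each non-auxiliary copy $y$ of $v$.
\item[(c)] $\|\phi\|^2_{xy,1}\lesssim d_v$ for $x=(v,1)$ and each other non-auxiliary copy $y$ of $v$.
\item[(d)] $\|\phi\|^2_{U,\infty}\lesssim d_A^{-1}$ whenever $B_0\subseteq U\subseteq B$.
\end{itemize}
None of these sets contains an auxiliary leg. So by Lemma \ref{smooth} (i), each of the at most $nr$ operators $G_{v,j}$ increases each of these norms by a factor of at most $K$. This gives (a) and (b). The bound (c) is created by $G_{v,j}$, according to Lemma \ref{smooth} (ii), and is preserved afterwards. For (d), start with the bound on $B_0$ from (\ref{flat0}). Add the legs $(v,r-3)$ of $U$ one by one, each at the moment when $G_{v,r-3}$ is applied, using Lemma \ref{smooth} (iii).

\smallskip\noindent
\emph{Step 3: Reflection.}
Let $Z$ be the matrix of $\phi$ with rows $L$ and columns $B$. We read $\phi_L=ZZ^*$ as a vector $\Psi$ on $L$ and a mirror image $L^*$. Equivalently, $\Psi$ is obtained from $\phi$ by applying the operator $\overline Z$, from $B$ to $L^*$. By (d) we have $\|Z\|^2\lesssim d_A^{-1}$. On the other hand,
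\[
\|\Psi\|^2=\tr\phi_B^2\geq\frac{(\tr\Pi_B\phi_B)^2}{\rk\Pi_B}\gtrsim d_A^{-1},
\]
because $\tr\Pi_B\phi_B\to1$. So $\hat\Psi=\Psi/\|\Psi\|$ satisfies
\begin{equation}\label{inherit}
\|\hat\Psi\|_{U,p}\lesssim\|\phi\|_{U,p}\quad\text{for } U\subseteq L,\qquad\qquad\|\hat\Psi\|^2_{L,1}\lesssim d_A,
\end{equation}
where the second estimate uses $\|\Psi\|_{L,1}=\tr\phi_L\leq1$. Since $\phi_L$ is Hermitian, the entropy of $\hat\Psi$ on any $U\subseteq L$ equals that on its mirror image $U^*$.

\smallskip\noindent
\emph{Step 4: The two sides agree on $A$.}
Fix $v\in A$. Put $x=(v,1)$, $y=(v,r-3)$, $L'=L\setminus\{x\}$ and $B'=B\setminus\{y\}$. For a number $\tau>0$ to be chosen, let $\Theta$ be the spectral projection of $\phi_{xy}$ for the eigenvalues $\geq\tau/d_v$. By (c) and (b),
\[
\|\phi-\Theta\phi\|^2\leq(\tau/d_v)^{1/2}\|\phi\|_{xy,1}\lesssim\tau^{1/2},\qquad\tr_x\Theta\leq(d_v/\tau)\,\phi_y\lesssim\tau^{-1}.
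\]
Let $Z_1$ be the matrix of $\Theta\phi$, and let $\Psi_1$ be the vector $ZZ_1^*$. Then
\[
\|\Psi-\Psi_1\|\leq\|Z\|\cdot\|\phi-\Theta\phi\|\lesssim\tau^{1/4}\|\Psi\|.
\]
We can therefore choose $\tau$ with $\tau^{-1}\lesssim1$ and $\|\Psi-\Psi_1\|\leq K^{-1}\|\Psi\|$.

Write $\Theta\phi=\sum_sa_s\otimes b_s$, where the $a_s$ form an orthonormal basis of the range of $\Theta$ on $xy$, and the $b_s$ are vectors on $L'B'$. Read $\overline{a_s}$ as an operator $C_s$ from $y$ to $x^*$, and $\overline{b_s}$ as an operator $D_s$ from $B'$ to $L'^*$. Then $\overline{Z_1}=\sum_sC_s\otimes D_s$, and by (d)
\[
\sum_sC_s^*C_s=\tr_x\Theta\lesssim1,\qquad\sum_sD_s^*D_s=(\Theta\phi)_{B'}\leq\phi_{B'}\lesssim d_A^{-1}.
\]
Now $\Psi_1$ arises from $\phi$ by applying $\overline{Z_1}$. So Lemma \ref{haag} and (c) give
\begin{equation}\label{cross}
\|\Psi_1\|^2_{xx^*,1}\lesssim d_A^{-1}\|\phi\|^2_{xy,1}\lesssim d_v\|\Psi_1\|^2 .
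\end{equation}
By Fannes' inequality \cite{wil}, two states of dimension $d$ whose difference has trace norm $\theta$ have entropies differing by at most $\theta\log d+1$. Here $\log d=O(N)$ and $\theta\to0$. So on $xx^*$ the entropies of $\hat\Psi$ and of $\Psi_1/\|\Psi_1\|$ differ by $o(N)$.

\smallskip\noindent
\emph{Step 5: The new array.}
Fix a large $N$, and let $S'$ be $1/N$ times the entropy of $\hat\Psi$. By (\ref{renyi}), (a)--(c), (\ref{inherit}) and (\ref{cross}) there is $\varepsilon=O(nr\delta)$ such that
\begin{gather*}
|S'(U_E)-h(E)|\leq\varepsilon,\qquad S'(L)\leq h(A)+\varepsilon,\\
S'(x),\,S'(y)\geq h(v)-\varepsilon,\qquad S'(xy)\leq h(v)+\varepsilon,
\end{gather*}
for $x=(v,1)$ and every other main copy $y$ of $v$. The same holds for the mirror images, and $S'(xx^*)\leq h(v)+\varepsilon$ if $v\in A$.

Regard the mirror image of a main copy of $v$ as a copy of $v^*$. By Lemma \ref{exch} (ii), any two of the copies of a variable in $V\cup V^*$ have conditional entropy at most $10\varepsilon$. So by Lemma \ref{exch} (i), the choice of copies affects entropies only by $O(n\varepsilon)$. The new array consists of the main legs and their mirror images, with factor $1/N$. If $A\neq V$, we trace out the mirror images of the copies of $A$. The claims on $h'(E)$ and $h'(E^*)$ follow by comparison with $U_E$ and $U_E^*$.

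Finally let $Y_j=V\times\{j\}$. Weak monotonicity gives
\[
S'(Y_1L^*)+S'(Y_2L^*)\geq S'(Y_1)+S'(Y_2).
\]
By Lemma \ref{exch} (i), applied to the main legs in $L$, the two terms on the left differ by $O(n\varepsilon)$. Hence $S'(Y_1L^*)\geq h(V)-O(n\varepsilon)$, and strong subadditivity yields
\[
S'(Y_1Y_1^*)\geq S'(Y_1^*)+S'(Y_1|L^*)\geq2h(V)-h(A)-O(n\varepsilon).
\]
The left side is within $O(n\varepsilon)$ of $h'(V\cup V^*)$, which finishes the proof.
\end{proof}

\begin{cor}\label{iter}
Let $r=2^n+8$ in Theorem \ref{copy}. Then the new array can be chosen with $2^{|V\cup V^*|}+8$ rows, if $\delta'$ is replaced by $2^{c_2n^2}\delta$ for an absolute constant $c_2\geq1$.
\end{cor}

\begin{proof}
The case $A=V$ of the theorem doubles $r-8$. After $n+1$ applications there are $2^{2n+1}+8$ rows. One more application, with the given set $A$, leaves at least $2^{2n}+8$ rows, and we trace out the surplus. Each of these $n+2$ steps multiplies the error by $2^{O(n)}$.
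\end{proof}

We return to the system from Section 2. From now on, implied constants may depend on this system, but on nothing else. Fix any state on the parties of Theorem \ref{main}, and a number $\delta>\Delta$.

By Lemma \ref{exch} (iii), the state is an array on $\mathcal V$ of defect at most $\Delta_0$, and $\Delta_0\geq0$. Each relation is either nonnegative by subadditivity, or it is a conditional entropy, which is at least $-|\mathcal V|\Delta_0$ by weak monotonicity. The definition of $\Delta$ thus shows that $\Delta\geq0$, and that the defect and all relations are at most $\delta$.

To build the tape, let $V^{(-2)}=\mathcal V$. Let $V^{(i+1)}$ be a copy of $\mathcal V$ that is identified with $V^{(i)}$ along $O^i$ and is otherwise new. Denote this overlap by $O(i)$, and put $V_m=V^{(-2)}\cup\cdots\cup V^{(m)}$. Write $X(i),F(i),T(i)$ for the variables $X^i,F^i,T^i$ of $V^{(i)}$, with lower indices as before. By the choice of the overlaps, for $i\geq-1$ the copy $V^{(i)}$ contains
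\[
X(i-1),\ldots,X(i+2),\qquad F(i-1),\,F(i),\,F(i+1),\qquad T(i),\,T(i+1),
\]
each in the role given by its position modulo $4$.

\begin{prop}\label{tape}
There are a constant $c_3$ and polymatroids $H_m$ on $V_m$, for $m\geq0$, such that the following hold with $\varepsilon_m=2^{c_3(m+1)^3}\delta$.
\begin{itemize}
\item[(i)] On each copy $V^{(i)}$ with $i\leq m$ we have $|H_m-h|\leq\varepsilon_m$.
\item[(ii)] With respect to $H_m$ we have $I(V^{(i+1)};V_i\,|\,O(i))\leq\varepsilon_m$ for $i<m$.
\item[(iii)] On subsets of $V_m$ we have $|H_{m+1}-H_m|\leq\varepsilon_{m+1}$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\delta_{-2}=\delta$. Suppose we have an array on $V_i$ with $2^{|V_i|}+8$ rows, profile $h_i$ and defect at most $\delta_i$. Apply Corollary \ref{iter} with $A=O(i)$, and call the new error $\delta_{i+1}=2^{c_2|V_i|^2}\delta_i$. In the new array we have $I(V_i^*;V_i|O(i))\leq4\delta_{i+1}$. We keep only $V_i$ and the mirror image $V^{(i+1)}$ of $V^{(i)}$, and trace out surplus rows. By strong subadditivity this does not increase the conditional mutual information.

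The $\delta_i$ grow at least geometrically, so the errors accumulated in $h_m$ are $O(\delta_m)$. As $|V_i|\leq(i+3)|\mathcal V|$, we have $\delta_m\leq2^{O((m+1)^3)}\delta$. Finally put $H_m(E)=h_m(E)+\delta_m|E|$. This function is submodular by strong subadditivity, and monotone by weak monotonicity.
\end{proof}

For a register $q$ and a word $w$ with $|w|\leq m$ we define
\[
X_q[w]=\bigcup_iX_{q,w_i}(i),\qquad F_q[w]=\bigcup_iF_{q,w_iw_{i+1}}(i),
\]
and $q_m(w)=H_m(X_q[w]\,|\,F_q[w])\geq0$. These numbers almost obey the rules.

\begin{lem}\label{transfer}
Let the rule $\varrho=(P,Q,f,\mathcal A)$ apply to $w$, let $fw$ be a word, and let $|w|<m$. Then
\[
\sum_{p\in P}p_m(w)\ \leq\ \sum_{q\in Q}q_m(fw)+O(m\varepsilon_m).
\]
\end{lem}

\begin{proof}
Write $H=H_m$, and let $\preceq$ denote an inequality up to $O(m\varepsilon_m)$. By Proposition \ref{tape} (i), each relation is $O(\varepsilon_m)$ on each copy $V^{(i)}$. For $1\leq l\leq m$, the set $X(l)$ lies in $V^{(l-2)}$, while $X(0),\ldots,X(l-1)$ lie in $V_{l-3}$. By (R1) and Proposition \ref{tape} (ii),
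\[
I(X(l);V_{l-3})\leq I(X(l);O(l-3))+I(V^{(l-2)};V_{l-3}\,|\,O(l-3))=O(\varepsilon_m).
\]
Together with the second relation in (R1), this shows that the sets $X_q(l)$, for all $q$ and $0\leq l\leq m$, have total correlation $\preceq0$. We refer to this as independence.

Put $X=X_P[w]$, $F=F_P[w]$, $X'=X_Q[fw]$ and $F'=F_Q[fw]$. Let $X_i'$ be the part of $X'$ at position $i$, let $T_i=T_{\varrho,w_{i-1}w_iw_{i+1}}(i)$, and let $T=\bigcup_iT_i$. By (R2) and independence,
\[
\sum_{p\in P}p_m(w)\preceq\sum_{p\in P}H(X_p[w])-H(F)\preceq H(X)-H(F)\leq H(X|F).
\]
By (R4) we have $H(T_i)\leq H(X_i')+O(\varepsilon_m)$ and $H(X'|XT)\preceq0$. Since $P\cap Q=\emptyset$, independence gives
\[
H(T)\preceq\sum_iH(X_i')\preceq H(X'|X)\preceq H(T|X).
\]
Hence $I(XF;T)\leq I(X;T)+H(F|X)\preceq0$, and so $H(X|F)\preceq H(X|FT)$.

Next use (R5) at a position where $w$ shows a triple from $\mathcal A$, and use (R3) to move from there through the whole word. This gives $H(X|X'FT)\preceq0$. Summing (R6) over all positions gives $H(F'|FT)\preceq0$. Therefore
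\[
H(X|FT)\preceq H(X'|FT)\preceq H(X'|F')\leq\sum_{q\in Q}q_m(fw).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Suppose that $M$ does not halt on input $k$. Put $m_t=k+4+\lceil\log(t+1)\rceil$. Then $|w^t|<m_t$ by (\ref{slow}), and $m_{t+1}\leq m_t+1$. Let $\sigma_t=\eta_{m_t}(w^t)$. The three rules for $\eta,\eta',\eta''$, Lemma \ref{transfer} and Proposition \ref{tape} (iii) give
\[
2\sigma_t\leq\sigma_{t+1}+O(m_{t+1}\varepsilon_{m_{t+1}})
\]
for all $t$. Since $m_t^3\leq4(k+5)^3+4\log^3(t+1)$, we have
\[
m_t\varepsilon_{m_t}\leq2^{O((k+1)^3)}\,2^{O(\log^3(t+1))}\,\delta .
\]
Moreover $\sigma_t\leq m_t(h(\mathcal V)+\varepsilon_{m_t})$, so $2^{-t}\sigma_t\to0$. Summing the inequalities with weights $2^{-t-1}$ yields
\[
\sigma_0\leq2^{O((k+1)^3)}\delta .
\]

Now work in $H_{m_0}$, where $m_0=k+4$. Let $a_j,b_j,g_j$ be the values of $\alpha_{m_0},\beta_{m_0},\gamma_{m_0}$ at $v_j$. Let $\preceq$ denote an inequality up to $2^{O((k+1)^3)}\delta$; this is not affected by summing polynomially many inequalities in $k$. Lemma \ref{transfer}, applied to the other eight rules, gives
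\[
a_{j+1}\preceq a_j,\qquad b_j\preceq b_{j+1}+a_j,\qquad g_{j+1}+b_j\preceq g_j\qquad(0\leq j\leq k+1),
\]
and $b_k\preceq2b_{k+1}+\sigma_0\preceq2b_{k+1}$. Thus $b_0-ja_0\preceq b_j$ for $j\leq k$. As $g_{k+2}\geq0$, we obtain
\[
2g_0\ \succeq\ 2\sum_{j=0}^{k+1}b_j\ \succeq\ 2\sum_{j=0}^{k-1}(b_0-ja_0)+3(b_0-ka_0)\ =\ (2k+3)b_0-k(k+2)a_0 .
\]
The numbers $a_0,b_0,g_0$ only involve variables of $V^{(0)}$. So they differ from $\ell_1,\ell_2,\ell_3$ by at most $2\varepsilon_{m_0}$. This proves $(*_k)$ with $\delta$ in place of $\Delta$, for an integer $c$ that depends only on the system. It remains to let $\delta$ decrease to $\Delta$.
\end{proof}

Corollary \ref{iter} is not tied to Turing machines. Any classical inequality that is derived from polymatroid inequalities and finitely many uses of the copy lemma has a quantum version.

\begin{ex}
The inequality of Zhang and Yeung \cite{zy} follows from the polymatroid inequalities after one copy over $\{3,4\}$. So there is a constant $C$ such that every state on $4\times24$ parties satisfies
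\[
2I(3;4)\leq I(1;2)+I(1;34)+3I(3;4|1)+I(3;4|2)+C\Delta_0 .
\]
Here the informations are taken in the first row, and $\Delta_0$ is the sum of all $S(x|y)$ over distinct copies of the same variable. This inequality is unconstrained. It does not follow from (\ref{ssa}): take a polymatroid that violates the classical inequality, and give each set of legs the rank of its set of variables.
\end{ex}

\begin{rem}
The number of parties in Corollary \ref{undec} is very large, and the argument says nothing about four parties. It also concerns exact validity only. Whether $\overline\Sigma_n$ can be approximated algorithmically to any given precision is not decided by our results.
\end{rem}

\section{Appendix}

\begin{lem}\label{exch}
Let some legs of a state be grouped into classes with at least four elements each, and let $\delta\geq0$.
\begin{itemize}
\item[(i)] Assume $S(x|y)\leq\delta$ for all distinct $x,y$ in the same class. Let $U,U'\,$ consist of one or two legs from each of the same $n$ classes, and let $Y$ be a set of legs outside all classes. Then
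\[
|S(UY)-S(U'Y)|\leq4n\delta .
\]
\item[(ii)] Let a class be the vertex set of a star, or of two stars whose centres are joined by an edge, where each star has at least three leaves. If $S(x|y)\leq\delta$ for all adjacent $x,y$, then $S(x|y)\leq5\delta$ for all distinct $x,y$ in the class.
\item[(iii)] The sum of $S(x|y)$ over all ordered pairs of distinct legs in a common class is nonnegative, and it is at least as large as each summand.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $x,y,z$ be distinct legs of one class, and let $W$ contain $y$ but neither $x$ nor $z$. By (\ref{ssa}),
\[
-\delta\leq-S(x|z)\leq S(x|W)\leq S(x|y)\leq\delta .
\]
Within each class we can pass from $U$ to $U'$ by adding or removing a leg at most four times, always keeping one or two legs. Each move changes the entropy by at most $\delta$.

(ii) Let $W$ be the path from $x$ to $y$. It has at most three edges, so $S(W)\leq S(y)+3\delta$. It has at most two inner vertices. Each inner vertex $o$ is a centre, and has a leaf $z\notin W$. By weak monotonicity, removing $o$ increases the entropy by at most $S(o|z)\leq\delta$.

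(iii) For fixed $x$, any two of the numbers $S(x|y)$ have nonnegative sum, by weak monotonicity. So any two or more of them have nonnegative sum. Since there are at least three for each $x$, the whole sum is nonnegative, and it remains so when one summand is removed.
\end{proof}

The next estimates are standard from the theory of the Haagerup tensor norm \cite{pau}.

\begin{lem}\label{haag}
Let $\phi$ be a vector in a product of two Hilbert spaces, and let $\Gamma=\sum_sC_s\otimes D_s$ map this product to another one. With trace norm and operator norm taken across the two factors, and $\|\cdot\|_2$ the Hilbert--Schmidt norm, we have
\begin{align*}
\|\Gamma\phi\|_1^2&\leq\Big\|\sum C_s^*C_s\Big\|\cdot\Big\|\sum D_s^*D_s\Big\|\cdot\|\phi\|_1^2,\\
\|\Gamma\phi\|_\infty^2&\leq\Big\|\sum C_sC_s^*\Big\|\cdot\Big\|\sum D_sD_s^*\Big\|\cdot\|\phi\|_\infty^2,\\
\|\Gamma\phi\|_1^2&\leq\Big(\sum\|C_s\|_2^2\Big)\cdot\Big\|\sum D_s^*D_s\Big\|\cdot\|\phi\|^2 .
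\end{align*}
\end{lem}

\begin{proof}
By the Schmidt decomposition, it suffices to prove the first estimate for $\phi=a\otimes b$. Then $\|\Gamma\phi\|_1\leq\sum\|C_sa\|\,\|D_sb\|$, and we apply the Cauchy--Schwarz inequality. The second estimate follows by duality from the first one for $\Gamma^*$. For the third, H\"older's inequality gives $\|\Gamma\phi\|_1\leq\sum\|C_s\|_2\,\|(1\otimes D_s)\phi\|$, and we apply Cauchy--Schwarz again.
\end{proof}

\begin{lem}\label{smooth}
Let $o,o',x,y$ be distinct legs and $K\geq1$. For $z\in\{o',x,y\}$ let $\Lambda_{oz}$ act on the legs $o,z$, with $0\leq\Lambda_{oz}\leq1$ and both partial traces at most $K$. Put $G=\Lambda_{oo'}\Lambda_{ox}\Lambda_{oy}\Lambda_{oo'}$. Then for every vector $\phi$ and every set $U$ of legs with $o,o'\notin U$:
\begin{itemize}
\item[(i)] $\|G\phi\|_{U,p}\leq K\|\phi\|_{U,p}$ for $p=1$ and $p=\infty$.
\item[(ii)] $\|G\phi\|_{xy,1}\leq K(\tr\Lambda_{ox})^{1/2}\|\phi\|$.
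\item[(iii)] If $x,y\notin U$, then $\|G\phi\|_{Uy,\infty}\leq K\|\phi\|_{U,\infty}$.
\end{itemize}
\end{lem}

\begin{proof}
Any nonempty product $C$ of the $\Lambda_{oz}$ is a contraction. Further, $CC^*$ is bounded by its first factor and $C^*C$ by its last one. Thus
\begin{equation}\label{thin}
\tr_oCC^*\leq K\qquad\text{and}\qquad\tr_oC^*C\leq K .
\end{equation}

(i) If $x,y\notin U$, then $G$ is a contraction acting outside $U$. Otherwise write $G=DCD'$, where $C$ is the product of those factors $\Lambda_{ox},\Lambda_{oy}$ whose second leg lies in $U$. Then $D$ and $D'$ are nonempty products acting outside $U$. With matrix units $e_{ab}$ on the leg $o$, write $C=\sum e_{ab}\otimes C_{ab}$ and put $D_{ab}=De_{ab}D'$. Then $G=\sum C_{ab}\otimes D_{ab}$, where $C_{ab}$ acts on $U$ and $D_{ab}$ on its complement. We compute
\begin{align*}
\sum C_{ab}C_{ab}^*&=\tr_oCC^*, & \sum D_{ab}D_{ab}^*&=D\,(1_o\otimes\tr_oD'D'^*)\,D^*,\\
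\sum C_{ab}^*C_{ab}&=\tr_oC^*C, & \sum D_{ab}^*D_{ab}&=D'^*(1_o\otimes\tr_oD^*D)\,D'.
\end{align*}
All four operators are at most $K$ by (\ref{thin}), so Lemma \ref{haag} applies.

(ii) Use the same decomposition for $U=\{x,y\}$, so that $C=\Lambda_{ox}\Lambda_{oy}$. Taking traces over the legs $o,x,y$, we get
\[
\sum\|C_{ab}\|_2^2=\tr(\Lambda_{ox}^2\Lambda_{oy}^2)\leq\tr(\Lambda_{ox}\Lambda_{oy})\leq K\tr\Lambda_{ox}.
\]
The third estimate of Lemma \ref{haag} gives the claim.

(iii) Let $W$ be the complement of $Uy$. Then $G$ acts on $Wy$ only, and $\|\phi_{Wy}\|=\|\phi\|^2_{U,\infty}$. Hence
\[
(G\phi)_W=\tr_y\big(G\,\phi_{Wy}\,G^*\big)\leq\|\phi\|^2_{U,\infty}\,\tr_yGG^* .
\]
Finally $\tr_yGG^*\leq\Lambda_{oo'}\Lambda_{ox}(\tr_y\Lambda_{oy})\Lambda_{ox}\Lambda_{oo'}\leq K$, and $\|(G\phi)_W\|=\|G\phi\|^2_{Uy,\infty}$.
\end{proof}

\end{document}
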